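\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{facs}[theo]{Facts}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{term}{Terminology}
\newtheorem*{mres}{The main result--A finiteness theorem for CM points}
\newtheorem*{link}{The link to $p$-adic Hodge theory}
\newtheorem*{appl}{Applications}
\newtheorem*{zero}{Zeros of Dedekind zeta functions}
\newtheorem*{conv}{Conventions and Notation}
\theoremstyle{remark}
\newtheorem{ttt}[theo]{}
\newtheorem{rems}[theo]{Remarks}
\newtheorem{exs}[theo]{Examples}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Fb}{\overline{\F}}
\newcommand{\Sb}{\overline{S}}
\newcommand{\Kb}{\overline{K}}
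\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Nm}{N}

\title[Finiteness of CM fibres]{Finiteness of CM fibres in\\ one-parameter families of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a smooth projective family over a curve defined over a number field. We show that only finitely many fibres have potentially abelian $\ell$-adic cohomology in a given degree, unless the period map is constant or of Shimura type. This is the Galois-theoretic form of the Andr\'e--Oort conjecture for arbitrary one-parameter families. The proof is $p$-adic, and uses the recent zero-free half-plane for Dedekind zeta functions. It applies to the Dwork pencils of all degrees $n\geq5$ and to Lefschetz pencils of hypersurfaces.
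\end{abstract}

\maketitle

\section{Introduction}

A non-isotrivial family of elliptic curves has infinitely many members with complex multiplication. In higher dimensions, this is the exception. The Andr\'e--Oort conjecture says that a subvariety of a Shimura variety containing a Zariski dense set of CM points is itself special. Under the generalised Riemann hypothesis, the case of curves was treated by B.~Edixhoven \cite{Ed} and A.~Yafaev \cite{Ya}. The conjecture is now a theorem, due to J.~Tsimerman \cite{Ts} for abelian varieties and to J.~Pila, A.~Shankar and J.~Tsimerman \cite{PST} in general.

Most families of varieties, however, are not governed by a Shimura variety. The quintic threefolds are the standard example. S.~Gukov and C.~Vafa \cite{GV} raised the question whether CM points are dense in such Calabi--Yau families, and B.~Klingler \cite[Conjecture~5.3]{Kl} conjectured that they can be Zariski dense only for variations of Hodge structure of Shimura type. There are results on special subvarieties of positive dimension, both on the Hodge side \cite{Ch} and on the Galois side \cite{Kr}. On a curve, finiteness of the CM points of bounded degree follows from the open image theorem of A.~Cadoret and A.~Tamagawa \cite{CaT}. We know of no earlier general result for CM points of unbounded degree.

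Complex multiplication may be defined by Hodge structures or by Galois representations. The two definitions agree for abelian varieties, and conjecturally always. We work with the second.

\begin{term}
Let $k\subset\C$ be a number field, $S$ a smooth, geometrically connected curve over $k$, and $f\colon X\to S$ a smooth projective morphism. Fix an integer $w\geq0$.

i) For $x\in S(\Qb)$, let $V_{x,\ell}$ be the $w$-th $\ell$-adic cohomology of the geometric fibre over $x$. Its \emph{algebraic monodromy group} $G_{x,\ell}$ is the Zariski closure of the image of $\Gal(\Qb/k(x))$ in $\GL(V_{x,\ell})$. We call $x$ a \emph{CM point} if $G^0_{x,\ell}$ is a torus for every prime $\ell$.

ii) For $s\in S(\C)$, let $H$ be the neutral component of the Zariski closure of the image of $\pi_1(S(\C),s)$ in $\GL(H^w(X_s(\C),\C))$. The Hodge filtration $F_s$ is a point of a flag variety, and we call $H\cdot F_s$ the \emph{monodromy orbit}.
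\end{term}

\begin{mres}
No condition is imposed on the weight, the Hodge numbers or the degenerate fibres.
\end{mres}

\begin{theo}[Andr\'e--Oort for one-parameter families]\label{main}
Suppose that, for some $s\in S(\C)$, the monodromy orbit has dimension at least two.

\textup{a)} Then $S(\Qb)$ contains only finitely many CM points.

\textup{b)} There are only finitely many $s\in S(\C)$ such that the Hodge structure $H^w(X_s(\C),\Q)$ has a commutative Mumford--Tate group and all its endomorphisms are absolute Hodge classes.
\end{theo}

\begin{rems}
i) The hypothesis is the one predicted by Klingler's conjecture. By \cite[Theorem~1]{An}, the lifted period map takes its values in a single monodromy orbit. If this is a point, the period map is constant. If it is a curve, the non-constant part of the period map is a dominant map to a Shimura curve.

ii) In part a), nothing is assumed about the Hodge structures of the fibres. Part b) covers all fibres whose complex multiplication is induced by algebraic correspondences. For the purely Hodge-theoretic form of Klingler's conjecture on curves, one would need Deligne's conjecture that Hodge classes are absolute. We do not prove that form, nor do we treat bases of higher dimension.

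iii) For abelian schemes, one obtains another proof of the Andr\'e--Oort conjecture for curves. It uses neither o-minimality, nor heights, nor Hecke correspondences.
\end{rems}

\begin{link}
To a CM point $x$, we attach a Galois number field $E_x$ generated by Frobenius eigenvalues. If $p$ splits completely in $E_x$, then every conjugate of $x$ has ordinary reduction at $p$, and its Hodge filtration is split by the slope decomposition. Our main step, Theorem~\ref{count}, shows that $S$ has only $O(p^2)$ points of this kind. On the other hand, the degree of $x$ is at least a power of the discriminant of $E_x$. A small split prime makes these two estimates incompatible.

The comparison of a Galois orbit with a small split prime is Edixhoven's strategy \cite{Ed}. Theorem~\ref{count} replaces his intersection with a Hecke correspondence, which is not available here. For abelian varieties and a fixed prime, canonical lifts on subvarieties were studied by B.~Moonen \cite{Mo} and T.~Scanlon \cite{Sc}. The use of an obstruction modulo $p^2$ goes back to M.~Raynaud \cite{Ra}, B.~Dwork and A.~Ogus \cite{DO}, and A.~Buium \cite{Bu}. Bounding ramification by the zeros of differentials is an idea of R.~Coleman \cite{Co}. Our estimate for the degree is modelled on \cite{Ya} and \cite{EV}.
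\end{link}

\begin{appl}
The hypothesis of Theorem~\ref{main} is usually easy to check. We do so for the following families in Section~\ref{sec_ex}.
\end{appl}

\begin{exs}\label{examples}
In each of these families, only finitely many smooth members have complex multiplication on their middle cohomology, in the sense of a) or of b) above.

i) The Dwork pencil $x_1^n+\dots+x_n^n=nt\,x_1\cdots x_n$, for every $n\geq5$.

ii) Any family of Calabi--Yau threefolds with $h^{2,1}=1$ over a curve whose monodromy is Zariski dense in $\mathrm{Sp}_4$.

iii) Any Lefschetz pencil, defined over $\Qb$, of hypersurfaces of degree at least three and positive dimension, other than plane cubics and cubic surfaces.
\end{exs}

\begin{zero}
The small split primes are supplied by the following results. They are classical under the generalised Riemann hypothesis. Their unconditional form rests on recent preprints, and they enter only at the end of the proof, in Section~\ref{sec_proof}.
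\end{zero}

\begin{facs}[Small split primes]\label{primes}
\textup{a)} There is some $\delta\in(0,\frac12]$ such that no Dedekind zeta function has a zero with real part greater than $1-\delta$.

\textup{b)} For every $D$, there is some $A_0$ with the following property. If $E/\Q$ is Galois of degree at most $D$ and $Y\geq(2+\log\Delta_E)^{A_0}$, then at least $\sqrt Y$ primes $p\leq Y$ split completely in $E$.
\end{facs}

\begin{proof}
a) This is the theorem of Cureton and Thorner \cite[Theorem~1.1]{CT}, which extends \cite{OA}. See also \cite{Li}.

b) Given a), the effective Chebotarev theorem \cite[Theorem~1.1]{FSW} shows that the number of these primes is $\mathrm{Li}(Y)/[E:\Q]+O(Y^{1-\delta}\log^2(Y\Delta_E))$. The implied constant depends only on $\delta$ and $D$.
\end{proof}

\begin{conv}
i) We write $N$ for the rank of $R^wf_*\Q$, $\Delta_E$ for the absolute discriminant of a number field $E$, and $G^0$ for the neutral component of an algebraic group $G$. Frobenius elements are geometric.

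ii) A basis of a filtered module is \emph{adapted} if it lifts a homogeneous basis of the associated graded module. We order it by increasing degree and divide matrices into blocks accordingly. The block sending degree $j$ to degree $i$ has \emph{degree} $i-j$. Thus, the filtration is preserved by the block lower triangular matrices.
\end{conv}

\section{The Hecke characters of a CM point}

In this section, we define the field $E_x$ and relate its discriminant to the degree of $x$. Recall that an algebraic Hecke character $\chi$ of a number field $k'$ has an infinity type $n\colon\Hom(k',\Qb)\to\Z$. It is defined by $\chi((\alpha))=\prod_\tau\tau(\alpha)^{n(\tau)}$, for $\alpha$ congruent to $1$ modulo the conductor.

\begin{lem}\label{hecke}
Let $x$ be a CM point. Then there are an extension $k'/k(x)$ of degree at most $3^{N^2}$ and algebraic Hecke characters $\chi_1,\dots,\chi_N$ of $k'$, with infinity types $n_1,\dots,n_N$, such that the following hold.

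\textup{a)} For every $\ell$, the restriction of $V_{x,\ell}\otimes\Qb_\ell$ to $\Gal(\Qb/k')$ is the direct sum of the $\ell$-adic realisations of the $\chi_j$.

\textup{b)} All complex absolute values of $\chi_j(\fa)$ equal $(\Nm\fa)^{w/2}$. One has $0\leq n_j\leq w$, and $n_j(\tau)+n_j(c\tau)=w$ for every complex conjugation $c$.

\textup{c)} The field $E_x$ generated by the values of all the $\chi_j$ is Galois over $\Q$, of degree at most $N!$. An element $\rho\in\Gal(\Qb/\Q)$ is trivial on $E_x$ if and only if $n_j(\rho^{-1}\tau)=n_j(\tau)$ for all $j$ and $\tau$.
\end{lem}

\begin{proof}
Choose a Galois stable lattice in $V_{x,3}$, and let $k'$ be the field that trivialises it modulo $3$. Every $\gamma$ in the image of $\Gal(\Qb/k')$ lies on the analytic one-parameter group $\gamma^{\Z_3}$, whose Zariski closure is connected. Hence, this image has the torus $G^0_{x,3}$ as its Zariski closure. So $V_{x,3}\otimes\Qb_3$ is a sum of characters, and two of them are equal as soon as their quotient has finite order.

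These characters are Hodge--Tate, hence locally algebraic, hence attached to algebraic Hecke characters $\chi_j$ \cite[Chapter~III]{Se}. For almost all primes $\fp$ of $k'$, the $\chi_j(\fp)$ are the roots of the characteristic polynomial of Frobenius. This polynomial lies in $\Z[T]$, is independent of $\ell$, and has roots of absolute value $(\Nm\fp)^{w/2}$ \cite{De74}.

a) By the Chebotarev theorem, the assertion holds up to semisimplification. But $V_{x,\ell}$ is semisimple, because $G^0_{x,\ell}$ is a torus.

b) The first and last assertions express purity. For $\fp$ above a prime that splits completely in the normal closure of $k'$, the algebraic integer $\chi_j(\fp)$ generates $\prod_\tau\tau(\fp)^{n_j(\tau)}$, and the $\tau(\fp)$ are pairwise coprime. Thus $n_j\geq0$, and therefore also $n_j\leq w$.

c) As the characteristic polynomials are rational, $\Gal(\Qb/\Q)$ permutes the $\chi_j$. This gives the first assertion. The character $\rho\circ\chi_j$ has infinity type $\tau\mapsto n_j(\rho^{-1}\tau)$. If this equals $n_j$, then $(\rho\circ\chi_j)/\chi_j$ has finite order, and is trivial by the above. The converse is clear.
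\end{proof}

\begin{prop}[Lower bound for the degree]\label{orbit}
There are positive constants $c_1,c_2,A$, depending only on $k$, $N$ and $w$, with the following property. Let $x$ be a CM point and $Y\geq2$ be such that $c_1Y^A<\Delta_{E_x}$. Then at most $c_2[k(x):k]$ primes $p\leq Y$ split completely in $E_x$.
\end{prop}

\begin{proof}
Put $E:=E_x$ and $k'':=k'E$. Then $[k'':E]\leq c_2[k(x):k]$, for $c_2:=3^{N^2}[k:\Q]$. For $\rho\in\Gal(E/\Q)$, define $n_j(\rho)$ by extending $\rho$ to $\Qb$ and restricting it to $k'$. By Lemma~\ref{hecke}.c), this does not depend on the extension. For ideals and elements of $E$, write
$$r_j(\mathfrak b):=\prod_{\rho\in\Gal(E/\Q)}\rho(\mathfrak b)^{n_j(\rho)}\,.$$
If $\fa$ is an ideal of $k''$ prime to the conductors, then $\chi_j(\Nm_{k''/k'}\fa)$ generates $r_j(\Nm_{k''/E}\fa)$. Indeed, it suffices to check this on a power of $\fa$ that has a generator congruent to $1$.

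Suppose that more than $[k'':E]$ primes $p\leq Y$ split completely, and choose a prime of $E$ above each. By class field theory, the norms from $k''$ form a subgroup of index at most $[k'':E]$ in the class group of $E$. Hence, two of the chosen primes, lying above $p_1\neq p_2$, satisfy
$$\fq_1\fq_2^{-1}=(\alpha)\Nm_{k''/E}\fa\,,$$
with $\alpha\in E^*$ and $\fa$ prime to the conductors. The element
$$\gamma_j:=p_2^w\,r_j(\alpha)\,\chi_j(\Nm_{k''/k'}\fa)\in E$$
generates $p_2^w\,r_j(\fq_1\fq_2^{-1})$. By Lemma~\ref{hecke}.b), it is an algebraic integer, all of whose complex absolute values equal $(p_1p_2)^{w/2}\leq Y^w$.

An automorphism of $E$ that fixes $\gamma_j$ fixes the ideal $r_j(\fq_1)$. As $p_1$ splits completely, it then fixes $n_j$. So the $\gamma_j$ generate $E$, according to Lemma~\ref{hecke}.c). Consequently, $E$ has a $\Q$-basis consisting of monomials in the $\gamma_j$ of degree less than $D:=N!$. Hadamard's inequality now yields $\Delta_E\leq D^DY^{2wD^2}$. Thus, $c_1:=D^D$ and $A:=2wD^2+1$ have the required property.
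\end{proof}

\section{Quasi-canonical points}

\begin{ttt}[Integral models]\label{model}
We are free to enlarge $k$, to remove finitely many points from $S$, and to pass to a finite covering. Indeed, the dimension of the monodromy orbit is unchanged, and CM points pull back to CM points. By Lemma~\ref{hecke}.c), the fields $E_x$ are unchanged, too.

By semistable reduction \cite{KKMS}, we may thus assume that $f$ extends to a semistable projective morphism over the smooth compactification $\Sb$, and that $\Sb\setminus S$ consists of $k$-rational points. The local monodromies are then unipotent. Let $B\subseteq\Sb\setminus S$ be the set of points at which they are nontrivial, and put $\omega:=\Omega^1_{\Sb}(\log B)$.

The logarithmic de Rham cohomology in degree $w$ is a vector bundle $M$ on $\Sb$, filtered by the Hodge subbundles $F^i$. The Gauss--Manin connection has zero residue outside $B$, so it is a map $\nabla\colon M\to M\otimes\omega$. We write
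$$\fg:=\bigoplus_i\Hom(\gr^iM,\gr^{i-1}M)\qquad\text{and}\qquad\theta:=\gr\nabla\in\Gamma(\Sb,\fg\otimes\omega)\,.$$

Spread out all these data over $\mathcal O_k[\frac1m]$, for some $m$. From now on, $p$ is a sufficiently large prime. We put $W:=W(\Fb_p)$ and $K:=W[\frac1p]$, denote by $\sigma$ the Frobenius of $W$, and choose an embedding $k\hookrightarrow K$.
\end{ttt}

\begin{facs}[The Fontaine--Laffaille structure]\label{FL}
\textup{a)} Let $R$ be the ring of a small affine open subset of the $p$-adic completion of $\Sb_W$, or the completed local ring $W[[s]]$ at a point outside $B$. Let $\Phi$ be a $\sigma$-linear lift of Frobenius to $R$, logarithmic along $B$. Then $M\otimes R$ carries a horizontal $\Phi$-linear map $\varphi$. In an adapted basis, its matrix is
$$g\mu\,,\qquad\text{for some } g\in\GL_N(R)\,,$$
where $\mu$ is the diagonal matrix acting as $p^i$ in degree $i$. The maps $\varphi$ for different lifts are related by Taylor's formula. Modulo $p$, a change of $\Phi$ multiplies $g$ on the right by a block upper unipotent matrix.

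\textup{b)} Let $\xi\in(\Sb\setminus B)(\Fb_p)$. The horizontal sections of $M$ over the open residue disc of $\xi$ form a $K$-vector space $D_\xi$ of dimension $N$, on which $\varphi$ acts independently of $\Phi$. Let $L/K$ be finite and $x\in S(L)$ lie in this disc. Then $V_{x,p}$ is a crystalline representation of $\Gal(\Kb/L)$. Its filtered $\varphi$-module is $D_\xi$, with the filtration obtained from the Hodge filtration of $M_x$ by evaluation at $x$.
\end{facs}

\begin{proof}
By \cite[Theorem~6.2]{Fa}, $M$ is a logarithmic Fontaine--Laffaille module associated with $R^wf_*\Z_p$. This contains a). Away from $B$, the connection has no poles. There, $M$ is a Fontaine--Laffaille module in the non-logarithmic sense, and b) is the specialisation at $x$ of the comparison in \cite[Theorem~2.6]{Fa}. For the description by parallel transport, see also \cite{BO}.
\end{proof}

\begin{defi}
A point $\xi\in(\Sb\setminus B)(\Fb_p)$ is \emph{ordinary} if the Newton polygon of $D_\xi$ equals the Hodge polygon of $M$. Equivalently, no leading principal block minor of $g$ vanishes at $\xi$, cf.\ \cite[\S1.3]{De81}.

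A point $x\in S(\Kb)$ is \emph{quasi-canonical} if it reduces to an ordinary point $\xi$ and, for every $i$, the part of slope $i$ of $D_\xi$ evaluates at $x$ into $F^iM_x$.
\end{defi}

\begin{lem}\label{cmqc}
Let $x$ be a CM point and suppose that $p$ splits completely in $E_x$. Then $\iota(x)$ is quasi-canonical, for every $k$-embedding $\iota\colon k(x)\hookrightarrow\Kb$.
\end{lem}

\begin{proof}
Choose a finite extension $L/K$ containing a conjugate of $k'$ compatible with $\iota$. Suppose that $\iota(x)$ has the same reduction as some $b\in B$. Let $s$ be a local equation for $b$ over $W$. By Abhyankar's lemma, $R^wf_*\Q_3$ is tamely ramified along $s=0$. The point $\iota(x)$ induces, on tame fundamental groups, the multiplication by the positive integer $v_L(s(\iota(x)))$. Hence, $G^0_{x,3}$ contains a positive power of the local monodromy at $b$. This is a nontrivial unipotent element of a torus, a contradiction.

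So Fact~\ref{FL}.b) applies. As $E_x$ embeds into $\Q_p$, Lemma~\ref{hecke}.a) shows that $V_{x,p}$ is a direct sum of one-dimensional representations of $\Gal(\Kb/L)$ over $\Q_p$. Thus, $D_\xi$ is a direct sum of weakly admissible filtered $\varphi$-modules of rank one. For each of these, the slope equals the jump of the filtration. The assertion follows.
\end{proof}

\section{Counting quasi-canonical points}

Throughout this section, we assume that the monodromy orbit has dimension at least two. In particular, the Hodge filtration is not horizontal, so that $\theta\neq0$.

\begin{theo}[Bound for the number of quasi-canonical points]\label{count}
There are constants $C$ and $p_0$ such that, for every prime $p>p_0$, the set $S(\Kb)$ contains at most $Cp^2$ quasi-canonical points.
\end{theo}

\begin{coro}[CM points split at a given prime]\label{split}
For $p>p_0$, there are at most $Cp^2$ CM points $x$ such that $p$ splits completely in $E_x$. Each of them satisfies $[k(x):k]\leq Cp^2$.
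\end{coro}

\begin{proof}
Combine Theorem~\ref{count} with Lemma~\ref{cmqc}. The $[k(x):k]$ embeddings $\iota$ yield distinct points.
\end{proof}

To prove the theorem, we may assume that the ordinary locus $U\subseteq\Sb_{\Fb_p}$ is not empty. We construct two sections over $U$ whose zeros control the quasi-canonical points.

\begin{ttt}[Two obstruction sections]\label{sections}
Choose, locally, an adapted basis and a lift $\Phi$. Over $U$, there is a unique factorisation
$$g\equiv u^-b\pmod p\,,$$
with $u^-$ block lower unipotent and $b$ block upper triangular. Let $a$ be the block diagonal part of $b$. By Fact~\ref{FL}.a), it does not depend on $\Phi$. Put
$$\beta:=\text{the part of degree $-1$ of } ba^{-1}\qquad\text{and}\qquad\psi:=a\,\theta^{(p)}a^{-1},$$
where $\theta^{(p)}$ is the matrix of the $p$-th powers of the entries of $\theta$.

A change of the adapted basis is given by a block lower triangular matrix $c$, with block diagonal part $c_0$. Modulo $p$, it replaces $g$ by $c^{-1}gc_0^{(p)}$, and hence $b$ by $c_0^{-1}bc_0^{(p)}$. Therefore, $\psi$ is a section of $\fg\otimes\omega^{p}$ over $U$, while $\beta$ is a local section of $\fg$ that depends on $\Phi$. We define
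$$\Xi:=\beta\wedge\psi\qquad\text{and}\qquad\Theta:=\theta\wedge\psi\,.$$
These take values in $\bigwedge^2\fg\otimes\omega^p$ and $\bigwedge^2\fg\otimes\omega^{p+1}$, respectively.
\end{ttt}

\begin{ttt}[The normal form on an ordinary disc]\label{normal}
Let $\xi\in U(\Fb_p)$, with completed local ring $W[[s]]$. By \cite[\S1.3]{De81} or \cite[Theorem~2.4.2]{Ka}, there are horizontal, $\varphi$-stable submodules $M_i\subseteq M\otimes W[[s]]$, complementary to $F^{i+1}$, such that $p^{-i}\varphi$ makes $M_i/M_{i-1}$ a unit root crystal. This crystal has a basis of horizontal sections fixed by $p^{-i}\varphi$. Lift it to $M_i\cap F^i$, for every $i$.

In the resulting adapted basis, $g$ is block upper unipotent. By Griffiths transversality, the connection matrix is purely of degree $-1$, and so equals $\theta$. Index the matrix entries of degree $-1$ by $\alpha$. Write $\theta_\alpha=u_\alpha\,ds$, and $\beta_\alpha\in W[[s]]$ for the entries of $g$ of that degree. As $a=1$, the coordinates of $\Xi$ and $\Theta$ are the reductions modulo $p$ of
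\begin{equation}\label{coords}
\beta_\alpha u_{\alpha'}^p-\beta_{\alpha'}u_\alpha^p\qquad\text{and}\qquad u_\alpha u_{\alpha'}^p-u_{\alpha'}u_\alpha^p\,.
\end{equation}
In characteristic $p$, the second expression factors as
\begin{equation}\label{moore}
u_\alpha\prod_{c\in\F_p}(u_{\alpha'}+c\,u_\alpha)\,.
\end{equation}
\end{ttt}

The next lemma recalls the canonical coordinates of \cite[\S1.4]{De81}, in the form we need.

\begin{lem}\label{serretate}
There are $q_\alpha\in1+(p,s)W[[s]]$ such that the functions $t_\alpha:=\log q_\alpha$ have the following properties.

\textup{a)} One has $dt_\alpha=\theta_\alpha$ and, for every lift $\Phi$, $\;\beta_\alpha=p^{-1}\Phi^*t_\alpha-t_\alpha$.

\textup{b)} If $x$ is a quasi-canonical point reducing to $\xi$, then $t_\alpha(x)=0$ for all $\alpha$.

\textup{c)} The section $\Xi$ does not depend on $\Phi$. In the coordinates \eqref{coords}, its derivative with respect to $s$ is $-\Theta$.
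\end{lem}

\begin{proof}
a) The part of slope $i$ of $D_\xi$ lies in $M_i$, and maps isomorphically onto the horizontal sections of $M_i/M_{i-1}$. Thus, there is a block upper unipotent matrix $P$ of analytic functions on the disc whose columns of degree $i$ form a basis of this part. It satisfies
$$dP+\theta P=0\qquad\text{and}\qquad g\mu\,\Phi^*P=P\mu\,.$$
Let $-t_\alpha$ be its entries of degree $-1$. The parts of degree $-1$ of these two equations are the two formulas asserted.

Now take $\Phi(s)=s^p$. Since $p^{-1}\sigma(t_\alpha(0))-t_\alpha(0)\in W$, one has $t_\alpha(0)\in pW$. So $q_\alpha:=\exp t_\alpha$ is defined as a power series. It satisfies $\Phi^*q_\alpha/q_\alpha^p=\exp(p\beta_\alpha)\in1+pW[[s]]$, and is therefore integral by the Dieudonn\'e--Dwork lemma.

b) The columns of $P(x)$ of degree $i$ lie in $F^i$. As $P$ is block upper unipotent, this means $P(x)=1$.

c) Replace $\Phi(s)$ by $\Phi(s)+p\varepsilon$. All derivatives of $t_\alpha$ of positive order are integral. So, by a) and Taylor's formula, $\beta_\alpha$ changes by $\varepsilon u_\alpha^p$ modulo $p$. This leaves \eqref{coords} unchanged. For $\Phi(s)=s^p$, part a) gives $d\beta_\alpha/ds\equiv s^{p-1}u_\alpha^p-u_\alpha\pmod p$. Differentiating \eqref{coords} now yields the last assertion.
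\end{proof}

The hypothesis on the monodromy orbit is used in the following proposition.

\begin{prop}[Non-vanishing]\label{nonzero}
For all sufficiently large $p$ such that $U\neq\emptyset$, the sections $\Theta$ and $\Xi$ are not identically zero.
\end{prop}

\begin{proof}
By Lemma~\ref{serretate}.c), it suffices to consider $\Theta$. We begin with a construction in characteristic zero. Let $S'\subseteq S$ be a dense open subset on which $\theta$ has no zero. Let $\cP_0\subseteq F^{-1}\End M$ be the preimage of the line in $\fg=\gr^{-1}\End M$ spanned by $\theta$. Define $\cP_{j+1}$ as the kernel of the linear map
$$\cP_j\longrightarrow(\End M/\cP_j)\otimes\omega$$
induced by $\nabla$. After shrinking $S'$, all these maps have constant rank, and the chain ends with a horizontal subbundle $\cP\subseteq\cP_0$. Spread out the construction so that the ranks remain constant. Let $\mathcal N$ be the scheme of finite type over $\mathcal O_k$ formed by the nilpotent elements of $\cP$ that do not lie in $F^0\End M$.

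Suppose that $\Theta=0$ for some large $p$, and use the normal form \ref{normal}. By \eqref{moore}, any two of the $u_\alpha$ are linearly dependent over $\F_p$, modulo $p$. They do not all vanish, since $\theta$ remains nonzero modulo large primes. Hence
$$\theta\equiv\nu\,u\,ds\pmod p\,,$$
for some nonzero $u\in\Fb_p[[s]]$ and a nonzero constant matrix $\nu$ of degree $-1$. Then $\nabla\nu=[\theta,\nu]=0$. Over $\Fb_p((s))$, the horizontal section $\nu$ lies in $\cP_0$, hence in every $\cP_j$. It is nilpotent and does not preserve the filtration. So $\mathcal N$ has a point in characteristic $p$.

If this happened for infinitely many $p$, then $\mathcal N$ would have a nonempty generic fibre, and thus a complex point $(s_0,\nu)$. Trivialise the local system near $s_0$. As $\cP$ is horizontal, the constant endomorphism $\nu$ lies in the fibre of $\cP_0$ at every $s$ near $s_0$. This says that the vector field defined by $\nu$ on the flag variety is tangent to the curve $s\mapsto F_s$. Moreover, it does not vanish at $F_{s_0}$. Therefore, the germ of this curve lies in the closure $Z$ of $\exp(\C\nu)\cdot F_{s_0}$. Since $\nu$ is nilpotent, $Z$ is an irreducible algebraic curve.

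By analytic continuation, the period map sends the whole universal covering of $S(\C)$ into $Z$. Its image is Zariski dense in $Z$ and stable under monodromy. Consequently, $Z$ is stable under $H$. Every monodromy orbit is then contained in $Z$, contrary to our hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
\emph{First step.} Counted with multiplicities, $\Xi$ and $\Theta$ have $O(p)$ zeros on $U$.

Let $h$ be the product of the leading principal block minors of $g$ modulo $p$. By the transformation rules in \ref{FL}.a) and \ref{sections}, it is a global section of $\lambda^{p-1}$, for the fixed line bundle $\lambda:=\bigotimes_{i=0}^w\det(M/F^{i+1})^{-1}$. By Cramer's rule, the entries of $hb$ and $ha^{-1}$ are regular everywhere, including at $B$. Hence, $h^4\Xi$ and $h^2\Theta$ are global sections of
$$\textstyle\bigwedge^2\fg\otimes\omega^p\otimes\lambda^{4(p-1)}\qquad\text{and}\qquad\bigwedge^2\fg\otimes\omega^{p+1}\otimes\lambda^{2(p-1)}\,.$$
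They are nonzero by Proposition~\ref{nonzero}. Over the model from \ref{model}, embed $\bigwedge^2\fg$ once and for all as a subbundle into a direct sum of line bundles. Each of our two sections then has a nonzero component, which is a section of a line bundle of degree $O(p)$. The claim follows.

\smallskip
\emph{Second step.} Let $e$ be the order of vanishing of $\Theta$ at $\xi\in U(\Fb_p)$. Then at most $4(e+1)^2$ quasi-canonical points reduce to $\xi$, and each has degree at most $e+1$ over $K$.

Choose $\alpha,\alpha'$ such that \eqref{moore} has order $e$, and write $q,q'$ for $q_\alpha,q_{\alpha'}$. Let $i,j$ be integers, not both divisible by $p$. By \eqref{moore}, the logarithmic derivative $iu_\alpha+ju_{\alpha'}$ of $q^iq'^j$ has order at most $e$ modulo $p$. Therefore, $q^iq'^j-1$ has order at most $e+1$ modulo $p$. By the Weierstrass preparation theorem, this series has at most $e+1$ zeros in the disc, each of degree at most $e+1$ over $K$.

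Now let $x$ be quasi-canonical. By Lemma~\ref{serretate}.b), $q(x)$ and $q'(x)$ are roots of unity of $p$-power order. They generate a cyclic group, of order $p^n$ say, and one of them is a generator. So $x$ is a zero of
$$q\,q'^j-1\qquad\text{or}\qquad q^jq'-1\,,\qquad\text{for some } 0\leq j<p^n.$$
In particular, $[K(x):K]\leq e+1$. As $K(x)$ contains the $p^n$-th roots of unity, this forces $p^n\leq2(e+1)$. Thus, $x$ is a zero of one of at most $4(e+1)$ series, each having at most $e+1$ zeros.

\smallskip
\emph{Third step.} If $e=0$ and a quasi-canonical point $x$ reduces to $\xi$, then $\Xi(\xi)=0$.

By the second step, $x$ is defined over $K$. Choose the coordinate $s$ so that $s(x)=0$, and take $\Phi(s)=s^p$. Lemma~\ref{serretate} gives $t_\alpha(0)=0$, and then $\beta_\alpha(0)=0$, for all $\alpha$. As $\Xi$ does not depend on $\Phi$, it vanishes at $\xi$.

\smallskip
\emph{Fourth step.} Conclusion.

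By the first and third steps, the points $\xi$ with $e=0$ contribute $O(p)$ quasi-canonical points. The others contribute at most $\sum4(e+1)^2\leq16\,(\sum e)^2=O(p^2)$.
\end{proof}

\section{Proof of the main theorem}\label{sec_proof}

\begin{proof}[Proof of Theorem~\ref{main}]
a) Let $x$ be a CM point and write $\Delta:=\Delta_{E_x}$. Take $A_0$ from Fact~\ref{primes}.b), for $D:=N!$, and put
$$Y_1:=\max\big\{(2+\log\Delta)^{A_0},\,(p_0+1)^2\big\}\,.$$
More than $p_0$ primes up to $Y_1$ split completely in $E_x$. So one of them satisfies $p_0<p\leq Y_1$, and Corollary~\ref{split} yields $[k(x):k]\leq CY_1^2$.

On the other hand, put $Y_2:=(\Delta/2c_1)^{1/A}$, with the constants of Proposition~\ref{orbit}. If $\Delta$ is large, then $Y_2\geq Y_1$. In that case, Fact~\ref{primes}.b) and Proposition~\ref{orbit} show that
$$\sqrt{Y_2}\leq c_2[k(x):k]\leq c_2CY_1^2\,.$$
The left-hand side grows like a power of $\Delta$, and the right-hand side like a power of $\log\Delta$. Hence, $\Delta$ is bounded independently of $x$, and so is $Y_1$. Every CM point therefore belongs to one of finitely many of the finite sets from Corollary~\ref{split}.

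b) Let $s$ be such a point. The endomorphism algebra of its Hodge structure contains a commutative semisimple $\Q$-algebra of dimension $N$. Being absolute Hodge classes, its elements commute with an open subgroup of the absolute Galois group of $k(s)$ \cite[Proposition~2.9]{De82}. Thus, for every $\ell$, the neutral component of the $\ell$-adic algebraic monodromy group of $X_s$ over $k(s)$ is a torus.

If $s$ were not algebraic, this torus would contain the connected geometric monodromy group. But $H$ is semisimple \cite[Corollaire~4.2.9]{De71} and nontrivial. So $s$ is algebraic, hence a CM point, and a) applies.
\end{proof}

\section{Explicit families}\label{sec_ex}

\begin{lem}\label{simple}
Suppose that the variation of Hodge structure $R^wf_*\Q$ has a direct summand with nontrivial Hodge filtration on which $H$ acts irreducibly, through an almost simple group of rank at least two. Then the monodromy orbit has dimension at least two.
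\end{lem}

\begin{proof}
The monodromy orbit maps onto the corresponding orbit for the summand. By irreducibility, the latter is not a point. It is not a curve either, since an almost simple group acting transitively on a curve is isogenous to $\mathrm{PGL}_2$.
\end{proof}

\begin{proof}[Proof for Examples~\ref{examples}]
In each case, we verify the assumption of Lemma~\ref{simple}.

i) Take the part of the primitive cohomology that is invariant under the diagonal automorphisms $x_i\mapsto\zeta_ix_i$, with $\zeta_i^n=\prod_i\zeta_i=1$. It has rank $n-1$, all its Hodge numbers equal one, and it is hypergeometric \cite[\S1]{HST}. By \cite{BH}, $H$ acts on it through $\mathrm{Sp}_{n-1}$ for $n$ odd, and through $\mathrm{SO}_{n-1}$ for $n$ even. For $n\geq5$, these groups are almost simple of rank at least two.

ii) This is immediate.

iii) Take the primitive cohomology. In the cases considered, it has rank at least six, and its Hodge filtration is nontrivial. By \cite{Be}, $H$ is its full symplectic or special orthogonal group.
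\end{proof}

The condition $n\geq5$ in i) cannot be weakened. For $n=3$ and $n=4$, the Dwork pencil contains infinitely many CM elliptic curves and infinitely many $K3$ surfaces of Picard rank $20$, respectively.

\end{document}
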